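\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\swapnumbers

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{numbered}[theorem]{}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\term}[1]{{\textit{\textbf{#1}}}}

\def\iA{\mathcal A}
\def\iB{\mathcal B}
\def\iS{\mathscr S}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Positive strictly singular operators]{Positive strictly singular
  operators without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{positive operator, invariant subspace, strictly singular
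  operator, quasinilpotent operator, irreducible semigroup}
\subjclass[2020]{Primary: 47A15, 47B65. Secondary: 46B42, 47B06, 47D03.}

\begin{abstract}
  Perron-Frobenius theory for compact operators on Banach lattices
  rests on the theorems of de~Pagter and Drnov\v sek, by which compact
  positive quasinilpotent operators, and semigroups of them, have
  invariant ideals. We show that for strictly singular operators not
  even an invariant subspace survives. We construct a separable
  reflexive Banach lattice and a positive, quasinilpotent, finitely
  strictly singular operator $T$ on it which has no non-trivial closed
  invariant subspaces. The same $T$ acts as a positive quasinilpotent
  operator without non-trivial closed invariant subspaces on
  $L_p[0,1]$ for every $1\le p<\infty$, and on every separable
  rearrangement invariant space on $[0,1]$. Thus, a positive
  quasinilpotent operator need not have an invariant subspace even on
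  $L_2$. The results hold over both real and complex scalars.
\end{abstract}

\maketitle

\section{Introduction}

A family of positive operators on a Banach lattice is called
\term{ideal irreducible} when its only common invariant closed ideals
are the two trivial ones. An operator is \term{transitive} when the
same is true of its invariant closed subspaces. By a theorem of
de~Pagter~\cite{dP}, a compact ideal irreducible operator on an
infinite-dimensional Banach lattice is never quasinilpotent, and
Drnov\v sek~\cite{Dr} proved the corresponding result for semigroups.
Building on this, Gao and Troitsky~\cite{GT} developed a
Perron-Frobenius theory for ideal irreducible semigroups which contain
a non-zero compact operator.

The structure theory of~\cite{GT} also applies when the semigroup
contains a strictly singular operator, \emph{provided that this
operator is not quasinilpotent}. It is natural to ask whether the
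proviso can be dropped, as it can for compact operators. Flores,
Tradacete, and Troitsky~\cite{FTT} showed that, under additional
assumptions on the lattice, positive strictly singular operators behave
much like compact ones and, in particular, have invariant subspaces. In
a general Banach lattice only the quasinilpotent case is in doubt,
since otherwise the spectral radius is an eigenvalue. This leads to a
basic question of the invariant subspace theory of Abramovich,
Aliprantis, and Burkinshaw: \emph{does every positive quasinilpotent
operator have a non-trivial closed invariant subspace?} They proved
that it does on $\ell_p$~\cite{AAB1}, and on arbitrary Banach lattices
under weak compactness assumptions~\cite{AAB2}; see
\cite[Chapter~10]{AA}. Schaefer~\cite{Sch} had shown that such an
operator may be ideal irreducible.

Without positivity, counterexamples are known. Read constructed a
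transitive quasinilpotent operator on $\ell_1$~\cite{R1} and a
transitive strictly singular operator on a non-reflexive space built
from James spaces~\cite{R2}; the latter is finitely strictly singular
by~\cite{CFPTT}. Sirotkin~\cite{Si} found a transitive operator on
$\ell_1$ whose matrix has just one negative entry. In 2026,
OpenAI~\cite{OAI} produced a quasinilpotent Hilbert space operator
without hyperinvariant subspaces, Anthropic~\cite{An} produced a
transitive operator on $\ell_2$, and quasinilpotent transitive
operators on reflexive $L_p$-spaces were given in~\cite{QLp}.

We answer both questions about positive operators in the negative with
a single example. \emph{There is a positive, quasinilpotent, finitely
strictly singular, transitive operator $T$ on a separable reflexive
Banach lattice} (Theorem~\ref{main-ss}). \emph{The same operator is
positive, quasinilpotent, and transitive on $L_p[0,1]$ for each
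$1\le p<\infty$} (Theorem~\ref{main-Lp}). With the word ``positive''
deleted, the second statement for $1<p<\infty$ belongs
to~\cite{An,QLp}. Our proof does not use those papers. We have not
compared it with their constructions, and we claim no priority for the
part of the argument that involves neither positivity nor strict
singularity.

The operator $T$ is a norm limit of operators $N_k\otimes\Id$, where
$N_k$ is a positive strictly triangular matrix and $N_{k+1}$ is a small
perturbation of $N_k\oplus N_k\oplus 0$. The perturbation joins the two
copies of $N_k$ into one Jordan block, and it also allows polynomials
in $N_{k+1}$ to act on the two copies almost independently. In
Section~\ref{sec:signed} we find the required perturbation with entries
of both signs; making a multiple of a high power imitate a low power is
a device that goes back to Read. In Section~\ref{sec:positive} we
remove the negative entries at the cost of a small positive eigenvalue,
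and then remove the eigenvalue. The second step uses a positive
counterpart of Herrero's approximation of normal operators by
nilpotents~\cite{He}. Section~\ref{sec:constr} defines $T$, and
Section~\ref{sec:trans} proves that it is transitive. In
Section~\ref{sec:ss} we build a lattice on which $T$ is strictly
singular, using the Gaussian growth of moments that underlies the
Rodin-Semyonov theorem~\cite{RS}. Section~\ref{sec:sg} returns to
irreducible semigroups.

Function spaces may be real or complex, but all matrices and
polynomials are real. We follow~\cite{AA,LT} for terminology.

\section{Nilpotent matrices close to multiples of their powers}
\label{sec:signed}

\begin{numbered}\label{notation}
  \emph{Chains and triangular matrices.} A \term{chain} is a finite
  non-empty linearly ordered set $I$ with a measure $\mu$ that gives
  each point positive mass. Let $A$ be a matrix taking functions on one
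  chain to functions on another. We write $\norm{A}$ for the larger of
  its norms $L_1\to L_1$ and $L_\infty\to L_\infty$. This norm is
  submultiplicative and is an increasing function of the moduli of the
  entries. By interpolation, it dominates the norm $L_p\to L_p$ for
  every $p$. Inequalities between matrices and the modulus $\abs{A}$
  are understood entrywise.

  A chain $J$ is an \term{extension} of $I$ if $I\subseteq J$ and $J$
  induces the given order and masses on $I$. In this case we identify a
  matrix $A$ on $I$ with $A\oplus 0$ on $J$, which has the same norm.
  The new points may lie anywhere between the old ones.

  A matrix $A=(a_{ji})$ on $I$ is \term{triangular} if $a_{ji}=0$
  unless $j>i$. Thus, our triangular matrices have zero diagonal and
  are nilpotent. A triangular matrix is \term{full} if $a_{ji}>0$
  whenever $j>i$. For a matrix or an operator $A$, we denote by
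  $\iA(A)$ the real linear span of $A,A^2,A^3,\dots$.
\end{numbered}

\begin{numbered}\label{cyclic}
  Let $N$ be a full triangular matrix on $\{1,\dots,d\}$. If the first
  non-zero coordinate of a vector $\xi$ is the $i$-th, then that of
  $N^l\xi$ is the $(i+l)$-th, as long as $i+l\le d$. Hence
  $N\xi,\dots,N^d\xi$ span the space of all vectors supported on
  $\{j:j>i\}$. It also follows that $N,\dots,N^{d-1}$ is a basis of
  $\iA(N)$. In particular, the unit ball of $\iA(N)$ consists of
  matrices $a(N)$, where $a(0)=0$, $\deg a<d$, and the coefficients of
  $a$ are bounded by a constant depending only on $N$ and the chain.
\end{numbered}

\begin{lemma}\label{signed}
  Let $N$ be a full triangular matrix on $I=\{1,\dots,d\}$. There is an
  ordered set $J$ with $d^2$ points, containing $I$ as an ordered
  subset, with the following property. One can find a triangular matrix
  $R$ on $J$ and a number $\delta>0$ so that both $R$ and
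  $\delta^{-1}R^d$ are as close to $N$ as desired.
\end{lemma}

\begin{proof}
  Let $E$ be a real vector space with basis $v_0,\dots,v_{d^2-1}$, and
  put $v_m=0$ for $m\ge d^2$. For $\delta\ge 0$, define operators on
  $E$ by
  \begin{displaymath}
    A_\delta v_m=
    \begin{cases}
      \delta v_{m+1} & \text{if $d$ divides $m+1$,}\\
      v_{m+1} & \text{otherwise,}
    \end{cases}
    \qquad Bv_m=v_{m+d}.
  \end{displaymath}
  Then $A_\delta^d=\delta B$. Define $\pi\colon E\to\mathbb R^d$ by
  $\pi v_{a+db}=N^{a+b}e_1$ for $0\le a,b<d$. Since $N^d=0$, we have
  \begin{equation}\label{intertw}
    \pi A_0=\pi B=N\pi.
  \end{equation}

  We change the basis, using a parameter $t>0$. If $m=db$, let $u_m$ be
  the vector in $\Span\{v_{db},v_{d(b+1)},\dots\}$ with
  $\pi u_m=e_{b+1}$. By~\ref{cyclic}, it exists, it is unique, and its
  coefficient at $v_m$ is non-zero. If $m=a+db$ with $1\le a<d$, put
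  \begin{displaymath}
    u_m=t^{-m}\bigl(v_m-v_{d(a+b)}\bigr).
  \end{displaymath}
  Here $\pi u_m=0$ and $d(a+b)>m$. Thus
  $\Span\{u_l:l\ge m\}=\Span\{v_l:l\ge m\}$ for every $m$, so that
  $A_\delta$ and $B$ have triangular matrices in the new basis.

  Let $J=\{0,\dots,d^2-1\}$ and identify $i\in I$ with $d(i-1)\in J$.
  In the new coordinates, $\pi$ is the restriction to $I$.
  By~\eqref{intertw}, the rows of $A_0$ and of $B$ indexed by $I$ are
  those of $N\oplus 0$. Consider an entry in position $(l,m)$ with
  $l\notin I$ and $l>m$. It is a constant multiple of $t^l$ if $m\in I$,
  and of $t^{l-m}$ if $m\notin I$. Therefore, the matrices of $A_0$ and
  $B$ both tend to $N\oplus 0$ as $t\to 0$. Fix a small $t$, and let $R$
  be the matrix of $A_\delta$ for a sufficiently small $\delta>0$.
\end{proof}

\section{Removing the negative entries}
\label{sec:positive}

\textbf{In this section, $N$ is a fixed full triangular matrix on a
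chain $I$ with $d$ points.} We need a version of Lemma~\ref{signed} in
which the perturbed matrix is positive. At first, we allow small
diagonal entries at some of the new points.

\begin{lemma}\label{diagonal}
  For every $\varepsilon>0$ there exist an extension $K$ of $I$ with
  $\mu(K\setminus I)<\varepsilon$, a set $K_0\subseteq K\setminus I$, a
  number $0<\rho<\varepsilon$, a triangular matrix $M\ge N$ on $K$, and
  a polynomial $g$ divisible by $z^d$ such that
  \begin{displaymath}
    \norm{M-N}<\varepsilon,\qquad
    \norm{g(M+\rho Q)-N}<\varepsilon,\qquad
    \int_0^\rho\abs{g'(z)}\,dz<\varepsilon,
  \end{displaymath}
  where $Q$ is the coordinate projection onto $K_0$.
\end{lemma}

\begin{proof}
  Take $J$ from Lemma~\ref{signed} and put $m=d^2$. Form $K$ by
  inserting a new point $j'$ immediately after each $j\in J$, and let
  $K_0=\{j':j\in J\}$. Give the points of $K\setminus I$ positive masses
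  with sum less than $\varepsilon$. Fix
  $0<\rho<\min\{\varepsilon,1\}$.

  For $s>0$, Lemma~\ref{signed} provides $R$ and $f(z)=z^d/\delta$,
  depending on $s$, with $\norm{R-N}<s^2$ and $\norm{f(R)-N}<s^2$. Put
  \begin{displaymath}
    C=s^{-1}\bigl(\rho-\abs{R}\bigr)^{-1}\abs{R-N},
    \qquad\text{where}\quad
    \bigl(\rho-\abs{R}\bigr)^{-1}=\sum_{l=0}^{m-1}\rho^{-l-1}\abs{R}^l.
  \end{displaymath}
  The matrix $C$ is positive and triangular, and $C\to 0$ as $s\to 0$.
  With respect to $K=J\cup K_0$, define
  \begin{displaymath}
    M=\begin{bmatrix} R+sC & (\rho-R)C\\ s\,\Id & 0\end{bmatrix}.
  \end{displaymath}
  This matrix is triangular in the order of $K$, and $M\to N$ as
  $s\to 0$. We have $M\ge N$ because $sC\ge\abs{R-N}$ and
  $(\rho-R)C\ge(\rho-\abs{R})C\ge 0$. Direct multiplication gives
  \begin{equation}\label{similar}
    M+\rho Q=
    \begin{bmatrix}\Id & C\\ 0 & \Id\end{bmatrix}
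    D
    \begin{bmatrix}\Id & -C\\ 0 & \Id\end{bmatrix},
    \qquad\text{where}\quad
    D=\begin{bmatrix} R & 0\\ s\,\Id & \rho+sC\end{bmatrix}.
  \end{equation}

  Let $g$ be any polynomial satisfying
  \begin{equation}\label{congr}
    g\equiv f\pmod{z^m}\qquad\text{and}\qquad
    g\equiv 0\pmod{(z-\rho)^m}.
  \end{equation}
  Then $z^d$ divides $g$. Since $R^m=C^m=0$, we have
  \begin{math}
    g(D)=\bigl[\begin{smallmatrix} f(R) & 0\\ Z & 0\end{smallmatrix}\bigr]
  \end{math}
  for some $Z$. The relation $Dg(D)=g(D)D$ reads
  $(\rho+sC)Z=ZR-sf(R)$, and iterating it we get
  \begin{displaymath}
    Z=-s\sum_{l=0}^{m-1}(\rho+sC)^{-l-1}f(R)R^l.
  \end{displaymath}
  So $Z$ does not depend on the choice of $g$, and $Z\to 0$ as
  $s\to 0$. By~\eqref{similar}, we can fix $s$ so that the first two
  required inequalities hold for every $g$ satisfying~\eqref{congr}.

  Let $g_0$ be one solution of~\eqref{congr}. Since
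  $g_0(0)=g_0(\rho)=0$, there is a smooth function $\psi$ with compact
  support in $(0,\rho)$ such that
  $\int_0^\rho\abs{g_0'-\psi'}<\varepsilon$. Let $h$ be a polynomial
  sufficiently close to $\psi(z)z^{-m}(z-\rho)^{-m}$ in $C^1[0,\rho]$.
  Then $g=g_0-z^m(z-\rho)^mh$ satisfies~\eqref{congr} and the third
  inequality.
\end{proof}

We will replace each diagonal entry $\rho$ with a large positive
nilpotent block on which $g$ is small. The next lemma supplies the
block. Its powers and norms are those of the convolution algebra
$\ell_1(\mathbb Z)$.

\begin{lemma}\label{measure}
  Let $h$ be a polynomial with $h(0)=0$ and
  $\int_0^1\abs{h'}<\varepsilon$. There is a finitely supported
  probability measure $\nu$ on $\{1,2,\dots\}$ with
  $\norm{h(\nu)}_1<\varepsilon$.
\end{lemma}

\begin{proof}
  Let $q$ be a large integer. For $1\le a\le q$, let $\nu_a$ be the
  uniform distribution on $\{1,\dots,q^a\}$, and put
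  $\nu=\frac1q\sum_{a=1}^q\nu_a$. For fixed $l\ge 1$, the measure
  $\nu^l$ is the average of the $q^l$ products
  $\nu_{a_1}*\dots*\nu_{a_l}$. The tuples $(a_1,\dots,a_l)$ whose
  maximum is attained more than once form a proportion at most $l^2/q$
  of all tuples. There are $l(a-1)^{l-1}$ tuples whose maximum is $a$
  and is attained once. For such a tuple, the product is an average of
  translates of $\nu_a$ by at most $lq^{a-1}$, so it is within $2l/q$
  of $\nu_a$. Consequently,
  \begin{displaymath}
    \nu^l=\frac1q\sum_{a=1}^q l\Bigl(\frac{a-1}{q}\Bigr)^{l-1}\nu_a+O(1/q).
  \end{displaymath}
  Taking a linear combination, we obtain
  \begin{displaymath}
    \norm{h(\nu)}_1\le
    \frac1q\sum_{a=1}^q\Bigl\lvert h'\Bigl(\frac{a-1}{q}\Bigr)\Bigr\rvert
    +O(1/q).
  \end{displaymath}
  The right-hand side tends to $\int_0^1\abs{h'}$ as $q\to\infty$.
\end{proof}

\begin{proposition}\label{positive}
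  For every $\varepsilon>0$ there exist an extension $I'$ of $I$ with
  $\mu(I'\setminus I)<\varepsilon$, a triangular matrix $N'\ge N$ on
  $I'$, and a polynomial $g$ divisible by $z^d$ such that
  \begin{displaymath}
    \norm{N'-N}<\varepsilon\qquad\text{and}\qquad
    \norm{g(N')-N}<\varepsilon.
  \end{displaymath}
\end{proposition}

\begin{proof}
  It is enough to obtain these estimates with $6\varepsilon$ in place
  of $\varepsilon$. Take $K$, $K_0$, $Q$, $\rho$, $M$, and $g$ from
  Lemma~\ref{diagonal}, and take $\nu$ from Lemma~\ref{measure} for
  $h(z)=g(\rho z)$. Let $H\ge 2$ be an integer. Form $I'$ from $K$ by
  splitting each $j\in K_0$ into $H$ consecutive points
  $(j,0),\dots,(j,H-1)$ of equal mass.

  Let $V$ be the matrix on $I'$ which is zero outside these blocks and
  acts on each block by
  \begin{displaymath}
    (Vx)(j,r)=\sum_{t=1}^{r}\nu(t)\,x(j,r-t).
  \end{displaymath}
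  It is positive and triangular, and $\norm{V}\le 1$. As $\nu$ is
  supported on the positive integers, $V^l$ is obtained from $\nu^l$ by
  the same formula. Hence
  $\norm{g(\rho V)}\le\norm{g(\rho\nu)}_1<\varepsilon$.

  Put $\xi(r)=\sqrt2\sin(\pi r/H)$ for $0\le r\le H$, and $\xi(r)=0$ for
  all other integers $r$. Define positive matrices $U$, from $K$ to
  $I'$, and $W$, from $I'$ to $K$, as follows. Both leave the
  coordinates in $K\setminus K_0$ unchanged, and for $j\in K_0$,
  \begin{displaymath}
    (Ux)(j,r)=\xi(r)x(j),\qquad
    (Wx)(j)=\frac1H\sum_{r=0}^{H-1}\xi(r)x(j,r).
  \end{displaymath}
  Then $WU=\Id$, $UNW=N$, and $\norm{U},\norm{W}\le\sqrt2$. The function
  $\xi$ has Lipschitz constant $O(1/H)$ on $\mathbb Z$, and $\nu$ has
  finite support. Therefore,
  \begin{equation}\label{almost}
    VU=UQ+o(1)\qquad\text{and}\qquad WV=QW+o(1),
  \end{equation}
  where $o(1)$ denotes a matrix whose norm tends to zero as
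  $H\to\infty$.

  Define $N'=UMW+\rho V$. This matrix is triangular, $N'\ge N$, and
  $\norm{N'-N}<3\varepsilon$. By~\eqref{almost},
  $N'U=U(M+\rho Q)+o(1)$, whence
  \begin{displaymath}
    g(N')U=Ug(M+\rho Q)+o(1).
  \end{displaymath}
  Let $P=\Id-UW$. Then $\norm{P}\le 3$ and $WP=0$, so
  that~\eqref{almost} gives $WV^lP=o(1)$ for every fixed $l\ge 0$. By
  induction, $(N')^lP=(\rho V)^lP+o(1)$ for each $l$. Altogether,
  \begin{displaymath}
    g(N')=g(N')UW+g(N')P=Ug(M+\rho Q)W+g(\rho V)P+o(1).
  \end{displaymath}
  Thus $\norm{g(N')-N}<6\varepsilon$ when $H$ is large.
\end{proof}

A \term{doubling} of $I$ is a chain $\widetilde I=I^+\cup I^-$ in which
every point of $I^+$ precedes every point of $I^-$, and $I^\pm$ is an
extension of $I\times\{\pm\}$. Here $I\times\{\pm\}$ carries the order
of $I$ and half of its masses. For matrices $A$ and $A'$ on $I$, we
write $A\oplus A'$ for the matrix on $\widetilde I$ which acts as $A$
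on $I\times\{+\}$, as $A'$ on $I\times\{-\}$, and as zero elsewhere.
The following is all that we will need from the first two steps.

\begin{corollary}\label{doubling}
  For every $\varepsilon>0$ there exist a doubling $\widetilde I$ of $I$
  with $\mu(\widetilde I)<\mu(I)+\varepsilon$ and a full triangular
  matrix $\widetilde N$ on $\widetilde I$ such that
  \begin{enumerate}
  \item\label{d-close} $\widetilde N\ge N\oplus N$ and
    $\norm{\widetilde N-N\oplus N}<\varepsilon$;
  \item\label{d-sep} for all $A$ and $A'$ in the unit ball of $\iA(N)$
    there is $B\in\iA(\widetilde N)$ with
    $\norm{B-A\oplus A'}<\varepsilon$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Apply Proposition~\ref{positive} with a number
  $\varepsilon'<\varepsilon$ to be specified. Let $I^+$ and $I^-$ be
  copies of $I'$ and $I$, respectively, with the masses halved. Let
  $\widetilde N_0$ act as $N'$ on $I^+$ and as $N$ on $I^-$. Obtain
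  $\widetilde N$ by adding a number $\theta>0$ to each entry of
  $\widetilde N_0$ below the diagonal. Since $g(N)=0$, for small
  $\theta$ we have
  \begin{displaymath}
    \norm{\widetilde N-N\oplus N}<\varepsilon'
    \qquad\text{and}\qquad
    \norm{g(\widetilde N)-N\oplus 0}<\varepsilon'.
  \end{displaymath}
  This gives~\eqref{d-close}. The matrices $G=g(\widetilde N)$ and
  $G'=\widetilde N-G$ belong to $\iA(\widetilde N)$ and are within
  $2\varepsilon'$ of $N\oplus 0$ and $0\oplus N$, respectively. Write
  $A=a(N)$ and $A'=b(N)$ as in~\ref{cyclic}, and put $B=a(G)+b(G')$. The
  bounds on the degrees and coefficients of $a$ and $b$ do not depend on
  $\varepsilon'$, and the norm is submultiplicative. So~\eqref{d-sep}
  holds if $\varepsilon'$ was chosen small enough.
\end{proof}

\section{Construction of the operator}
\label{sec:constr}

\begin{numbered}\label{induction}
  \emph{The matrices.} We define chains $I_k$, full triangular matrices
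  $N_k$ on $I_k$, and positive numbers $\delta_k$ and $\eta_k$. Write
  $d_k$ for the number of points of $I_k$, and put $c_k=2^{-kd_k}$. Let
  $I_0$ be one point of mass one, $N_0=0$, and
  $\delta_0=\eta_0=\frac12$.

  Let $k\ge 1$. Apply Corollary~\ref{doubling} to $N_{k-1}$ with
  $\varepsilon=c_{k-1}\eta_{k-1}$, and call the resulting chain and
  matrix $I_k=I_k^+\cup I_k^-$ and $N_k$. For functions on $I_k$, write
  $\langle\xi,\zeta\rangle=\int\xi\zeta\,d\mu$. Let $Z_k$ be the compact
  set of all pairs $(\xi,\zeta)$ of complex functions on $I_k$ such that
  \begin{displaymath}
    \norm{\xi}_1\le 2,\qquad\norm{\zeta}_1\le 2,\qquad
    \int_{I_k^+}\abs{\xi}\,d\mu\ge\tfrac14,\qquad
    \int_{I_k^-}\abs{\zeta}\,d\mu\ge\tfrac14.
  \end{displaymath}
  For such a pair, the span of $N_k\xi,\dots,N_k^{d_k}\xi$ contains all
  functions supported on $I_k^-$, by~\ref{cyclic}. Hence it is not
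  annihilated by $\zeta$. By compactness, there is $\gamma_k>0$ with
  \begin{equation}\label{gamma}
    \sum_{l=1}^{d_k}\abs{\langle N_k^l\xi,\zeta\rangle}\ge\gamma_k
    \qquad\text{for all }(\xi,\zeta)\in Z_k.
  \end{equation}
  Put
  \begin{equation}\label{delta}
    \delta_k=\min\Bigl\{\frac{\delta_{k-1}}{4},\frac{\gamma_k}{kd_k}\Bigr\}.
  \end{equation}
  Finally, choose $0<\eta_k\le\min\{\delta_k,\eta_{k-1}/2\}$ so small
  that
  \begin{equation}\label{eta}
    2\eta_k\sum_{l=1}^{d_k-1}l\abs{a_l}\le\delta_k
    \qquad\text{whenever}\qquad
    \Bigl\lVert\sum_{l=1}^{d_k-1}a_lN_k^l\Bigr\rVert\le 1.
  \end{equation}
  This is possible by~\ref{cyclic}, and it completes the induction.
  Since $\sum_k\eta_k\le 1$, we have $\norm{N_k}\le 1$ and
  $\mu(I_k)\le 2$ for all $k$.
\end{numbered}

\begin{numbered}\label{space}
  \emph{The measure space.} Let $\Sigma_k$ be the set of all sequences
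  of signs $\omega=(\omega_{k+1},\omega_{k+2},\dots)$, with the fair
  coin-tossing measure $d\omega$. Let $\Omega_k=I_k\times\Sigma_k$, with
  the product measure. The inclusion
  $I_k\times\{+,-\}\subseteq I_{k+1}$ gives a measure preserving
  inclusion $\Omega_k\subseteq\Omega_{k+1}$. Put
  $\Omega=\bigcup_k\Omega_k$, and denote the resulting measure by $\mu$
  again. This is a non-atomic standard measure space with
  $1\le\mu(\Omega)\le 2$. After normalization, it is isomorphic to
  $[0,1]$.

  A function has \term{level} $k$ if it vanishes off $\Omega_k$ and, on
  $\Omega_k$, depends only on the coordinate in $I_k$. These functions
  form an increasing sequence of subspaces whose union is dense in
  $L_1(\mu)$.
\end{numbered}

\begin{numbered}\label{weights}
  \emph{Weights.} For $n\ge 0$, define $w_n$ on $\Omega$ as follows. If
  $i$ is the $r$-th point of $I_n$, where $1\le r\le d_n$, put
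  $w_n(i,\omega)=2^{-nr}$. Off $\Omega_n$, put $w_n=c_n$. Then $w_0=1$
  and $c_n\le w_n\le 2^{-n}$. For an operator $S$ on $L_1(\mu)$, let
  \begin{displaymath}
    \norm{S}_{(n)}=\sup_{1\le p\le\infty}
    \norm{w_nSw_n^{-1}}_{L_p\to L_p}
    \qquad\text{and}\qquad
    \norm{S}_*=\sup_{n\ge 0}\norm{S}_{(n)}.
  \end{displaymath}
  The operators with $\norm{S}_*<\infty$ form a Banach algebra $\iB$.
  The weights with $n\ge 1$ are included for the sake of strict
  singularity, but they will also give quasinilpotence.
\end{numbered}

A \term{$k$-field} is a function $F$ from $\Sigma_k$ to the triangular
matrices on $I_k$ which depends on finitely many signs. Put
$\norm{F}=\max_\omega\norm{F(\omega)}$. For $x\in L_1(\mu)$, define
$\widehat Fx$ to be zero off $\Omega_k$, and on $\Omega_k$ let
\begin{displaymath}
  (\widehat Fx)(\cdot,\omega)=F(\omega)\,x(\cdot,\omega).
\end{displaymath}
The $(k+1)$-field $\omega\mapsto F(+,\omega)\oplus F(-,\omega)$ defines
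the same operator and has the same norm.

\begin{lemma}\label{field}
  Let $F$ be a $k$-field, where $k\ge 1$. Then
  $\norm{\widehat F}_{(n)}\le 2^{-n}\norm{F}$ for all $n\ge k$, and
  $\norm{\widehat F}_*\le\norm{F}/c_{k-1}$.
\end{lemma}

\begin{proof}
  The operator $w_n\widehat Fw_n^{-1}$ acts on the fibre over $\omega$
  by the matrix obtained from $F(\omega)$ by multiplying its $(j,i)$
  entry by $w_n(j,\omega)/w_n(i,\omega)$. Only the entries with $j>i$
  matter. If $n\ge k$, then the map
  $i\mapsto(i,\omega_{k+1},\dots,\omega_n)$ from $I_k$ to $I_n$ is
  strictly increasing, so this factor is at most $2^{-n}$. If $n<k$, the
  factor is at most $1/c_n\le 1/c_{k-1}$. Both estimates now follow
  from~\ref{notation} and Fubini's theorem.
\end{proof}

Let $T_k$ be the operator defined by the constant field $N_k$. By
Corollary~\ref{doubling}\eqref{d-close} and Lemma~\ref{field}, we have
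$T_{k+1}\ge T_k\ge 0$ and $\norm{T_{k+1}-T_k}_*\le\eta_k$.
\textbf{From now on, $T$ denotes the limit of $(T_k)$ in $\iB$.} Thus,
\begin{equation}\label{limit}
  T\ge T_k\ge 0,\qquad \norm{T_k}_*\le 1,\qquad\norm{T}_*\le 1,\qquad
  \norm{T-T_k}_*\le 2\eta_k.
\end{equation}
Applying Lemma~\ref{field} to $T_n$, we also get
\begin{equation}\label{small}
  \norm{T}_{(n)}\le 2^{-n}+2\eta_n\to 0\qquad\text{as }n\to\infty.
\end{equation}

The main property of $T$ is that its polynomials can act on different
fibres independently, with an error that does not grow with the number
of fibres.

\begin{proposition}\label{fibres}
  If $F$ is a $k$-field with values in $\iA(N_k)$, then
  $\dist\bigl(\widehat F,\iA(T)\bigr)\le 2\delta_k\norm{F}$ in $\iB$.
\end{proposition}

\begin{proof}
  Suppose that $F$ depends only on $\omega_{k+1},\dots,\omega_{k+r}$. We
  use induction on $r$, for all $k$ simultaneously. We may assume that
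  $\norm{F}=1$.

  If $r=0$, then $F=a(N_k)$ with $a(z)=\sum_{l=1}^{d_k-1}a_lz^l$, and
  $\widehat F=a(T_k)$. By~\eqref{limit},
  $\norm{T^l-T_k^l}_*\le 2l\eta_k$. So~\eqref{eta} gives
  $\norm{\widehat F-a(T)}_*\le\delta_k$.

  Let $r\ge 1$. By Corollary~\ref{doubling}\eqref{d-sep}, there is a
  $(k+1)$-field $G$ with values in $\iA(N_{k+1})$, depending only on
  $\omega_{k+2},\dots,\omega_{k+r}$, such that
  \begin{displaymath}
    \norm{G(\omega)-F(+,\omega)\oplus F(-,\omega)}<c_k\eta_k
    \qquad\text{for all }\omega\in\Sigma_{k+1}.
  \end{displaymath}
  Then $\norm{G}\le 2$, and
  $\norm{\widehat G-\widehat F}_*\le\eta_k\le\delta_k$ by
  Lemma~\ref{field}. The induction hypothesis for $G$
  and~\eqref{delta} yield
  \begin{displaymath}
    \dist\bigl(\widehat F,\iA(T)\bigr)
    \le\delta_k+4\delta_{k+1}\le 2\delta_k.\qedhere
  \end{displaymath}
\end{proof}

\section{Absence of invariant subspaces}
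\label{sec:trans}

Call a Banach function space $X$ on $\Omega$ \term{admissible} if
$L_\infty\subseteq X\subseteq L_1$, the norm of $X$ is order
continuous, and every $S\in\iB$ acts on $X$ with norm at most
$\norm{S}_*$. For example, $L_p(\mu)$ is admissible for
$1\le p<\infty$. By order continuity, every continuous functional on
such an $X$ has the form $\langle x,y\rangle=\int xy\,d\mu$ for a
measurable function $y$ with $xy\in L_1$ for all $x\in X$; see
\cite[Section~1.b]{LT}. In particular, $y\in L_1$.

\begin{theorem}\label{transitive}
  Let $X$ be admissible. For every non-zero $x\in X$, the span of
  $Tx,T^2x,\dots$ is dense in $X$. In particular, $T$ is transitive on
  $X$.
\end{theorem}

\begin{proof}
  Otherwise, there are non-zero $x\in X$ and $y\in X^*$ with
  $\langle Sx,y\rangle=0$ for all $S\in\iA(T)$. Normalize them so that
  $\norm{x}_1=\norm{y}_1=1$. Choose $m$ and functions $x_0$ and $y_0$ of
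  level $m$ with
  \begin{displaymath}
    \norm{x_0}_1=\norm{y_0}_1=1,\qquad
    \norm{x-x_0}_1<\tfrac1{16},\qquad\norm{y-y_0}_1<\tfrac1{16}.
  \end{displaymath}

  Fix $k>m$. The function $x_0(\cdot,\omega)$ on $I_k$ does not depend
  on $\omega\in\Sigma_k$. It is supported on the two copies of $I_{k-1}$
  and takes the same values on both. So its restrictions to $I_k^+$ and
  $I_k^-$ each have $L_1$-norm $\frac12$. The same is true of $y_0$. By
  Markov's inequality, the two estimates
  \begin{displaymath}
    \norm{(x-x_0)(\cdot,\omega)}_1\le\tfrac14
    \qquad\text{and}\qquad
    \norm{(y-y_0)(\cdot,\omega)}_1\le\tfrac14
  \end{displaymath}
  hold together with probability at least $\frac12$. For these $\omega$,
  the pair $\bigl(x(\cdot,\omega),y(\cdot,\omega)\bigr)$ lies in $Z_k$.
  Put
  \begin{displaymath}
    u_l(\omega)=\bigl\langle N_k^lx(\cdot,\omega),y(\cdot,\omega)\bigr\rangle.
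  \end{displaymath}
  This function is integrable because $(T_k^lx)y\in L_1$.
  From~\eqref{gamma} we get
  \begin{equation}\label{lower}
    \sum_{l=1}^{d_k}\int_{\Sigma_k}\abs{u_l}\,d\omega\ge\frac{\gamma_k}{2}.
  \end{equation}

  On the other hand, let $\varphi\colon\Sigma_k\to[-1,1]$ depend on
  finitely many signs. Then $F(\omega)=\varphi(\omega)N_k^l$ is a
  $k$-field with values in $\iA(N_k)$, and $\norm{F}\le 1$. Since $y$
  annihilates $\iA(T)x$, Proposition~\ref{fibres} gives
  \begin{displaymath}
    \Bigl\lvert\int_{\Sigma_k}\varphi u_l\,d\omega\Bigr\rvert
    =\abs{\langle\widehat Fx,y\rangle}
    \le 2\delta_k\norm{x}_X\norm{y}_{X^*}.
  \end{displaymath}
  Such functions $\varphi$ form a norming set for the real space
  $L_1(\Sigma_k)$. Treating the real and the imaginary parts of $u_l$
  separately, we obtain
  $\int\abs{u_l}\,d\omega\le 4\delta_k\norm{x}_X\norm{y}_{X^*}$.
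  Together with~\eqref{lower} and~\eqref{delta}, this gives
  \begin{displaymath}
    \frac{\gamma_k}{2}\le 4d_k\delta_k\norm{x}_X\norm{y}_{X^*}
    \le\frac{4\gamma_k}{k}\norm{x}_X\norm{y}_{X^*},
  \end{displaymath}
  which is false for large $k$.
\end{proof}

A positive operator is \term{strongly expanding} if it maps every
non-zero positive vector to a quasi-interior one. In an admissible
space, the latter means a function that is positive almost everywhere.

\begin{corollary}\label{expanding}
  The operator $T$ is strongly expanding on every admissible space.
\end{corollary}

\begin{proof}
  Let $x>0$ and $l\ge 1$. As $N_k$ is full and $N_k^l$ is triangular,
  $N_k^l\le CN_k$ for some $C$ depending on $k$ and $l$. Hence
  $0\le T_k^lx\le CTx$. Letting $k\to\infty$, we see that $T^lx$ lies in
  the closed ideal generated by $Tx$. This ideal is the whole space by
  Theorem~\ref{transitive}.
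\end{proof}

\begin{theorem}\label{main-Lp}
  There is a positive operator which is quasinilpotent, strongly
  expanding, and transitive on $L_p[0,1]$ for every $1\le p<\infty$ and,
  more generally, on every separable rearrangement invariant space on
  $[0,1]$.
\end{theorem}

\begin{proof}
  Identify $\Omega$, with normalized measure, with $[0,1]$, and let $X$
  be such a space. Its norm is order continuous, and
  $L_\infty\subseteq X\subseteq L_1$. By Calder\'on's theorem
  \cite[Theorem~2.a.10]{LT}, an operator that is a contraction on both
  $L_1$ and $L_\infty$ is a contraction on $X$. So $X$ is admissible,
  and Theorem~\ref{transitive} and Corollary~\ref{expanding} apply.
  Multiplication by $w_n$ is an automorphism of $X$. Hence the spectral
  radius of $T$ on $X$ is at most
  $\norm{w_nTw_n^{-1}}_{X\to X}\le\norm{T}_{(n)}$, which tends to zero
  by~\eqref{small}.
\end{proof}

\section{A reflexive lattice on which $T$ is strictly singular}
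\label{sec:ss}

An operator $S$ is \term{finitely strictly singular} if for every
$\varepsilon>0$ there is $r$ such that every $r$-dimensional subspace of
its domain contains a unit vector $x$ with $\norm{Sx}<\varepsilon$.
These operators form a closed operator ideal which lies between the
compact and the strictly singular operators.

The $L_p$-norm of a standard Gaussian variable $\Gamma$, real or
complex, tends to infinity with $p$. So we may choose exponents
$2\le p_0<p_1<\dots$ such that $c_n\norm{\Gamma}_{p_n}>2n$ for all $n$,
in both cases. Let $Y$ be the space of all measurable functions on
$\Omega$ with
\begin{displaymath}
  \norm{x}_Y=\Bigl(\sum_{n=0}^\infty\norm{w_nx}_{p_n}^2\Bigr)^{1/2}<\infty.
\end{displaymath}

\begin{lemma}\label{Y}
  The space $Y$ is a separable reflexive Banach lattice, and it is
  admissible.
\end{lemma}

\begin{proof}
  The map $x\mapsto(w_nx)_n$ is a lattice isometry of $Y$ onto a closed
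  sublattice of the $\ell_2$-sum of the spaces $L_{p_n}(\mu)$. Hence $Y$
  is separable and reflexive, and therefore has order continuous norm.
  We have $L_\infty\subseteq Y$ because $w_n\le 2^{-n}$, and
  $Y\subseteq L_2$ because $w_0=1$. For $S\in\iB$, the inequalities
  $\norm{w_nSx}_{p_n}\le\norm{S}_{(n)}\norm{w_nx}_{p_n}$ show that
  $\norm{Sx}_Y\le\norm{S}_*\norm{x}_Y$.
\end{proof}

\begin{lemma}\label{inclusion}
  The inclusion $Y\to L_2(\mu)$ is finitely strictly singular.
\end{lemma}

\begin{proof}
  Fix $n\ge 1$ and put $p=p_n$. Let $E$ be an $r$-dimensional subspace
  of $Y$, with a basis $x_1,\dots,x_r$ that is orthonormal in $L_2$. The
  function $\sigma=\bigl(\sum_i\abs{x_i}^2\bigr)^{1/2}$ has
  $\norm{\sigma}_2=\sqrt r$. As $\mu(\Omega)\le 2$, it follows that
  $\norm{\sigma}_p\ge\sqrt{r/2}$.

  Let $(a_1,\dots,a_r)$ be uniformly distributed on the Euclidean unit
  sphere of $\mathbb R^r$ or $\mathbb C^r$, according to the scalar
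  field. By rotation invariance and Fubini's theorem,
  \begin{displaymath}
    \mathbb E\Bigl\lVert\sum_{i=1}^ra_ix_i\Bigr\rVert_p^p
    =\norm{\sigma}_p^p\;\mathbb E\abs{a_1}^p
    \ge 2^{-p/2}\,\mathbb E\abs{\sqrt r\,a_1}^p.
  \end{displaymath}
  As $r\to\infty$, the variable $\sqrt r\,a_1$ converges in distribution
  to $\Gamma$. By Fatou's lemma, its $L_p$-norm exceeds $2n/c_n$ once
  $r$ is large enough, and how large depends only on $n$. For such $r$,
  there is $x\in E$ with $\norm{x}_2=1$ and $\norm{x}_p\ge n/c_n$. Then
  $\norm{x}_Y\ge c_n\norm{x}_p\ge n$.
\end{proof}

\begin{theorem}\label{main-ss}
  On the separable reflexive Banach lattice $Y$, the operator $T$ is
  positive, strongly expanding, quasinilpotent, and finitely strictly
  singular, and it has no non-trivial closed invariant subspaces.
\end{theorem}

\begin{proof}
  In view of Lemma~\ref{Y}, Theorem~\ref{transitive}, and
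  Corollary~\ref{expanding}, only quasinilpotence and finite strict
  singularity remain. Let $\varepsilon>0$. By~\eqref{small}, there is
  $m$ such that $\norm{T}_{(n)}\le\varepsilon$ for all $n\ge m$.

  The norms $\norm{\cdot}_{(n)}$ with $n\le m$ are equivalent to each
  other. So there is a constant $C$ with
  $\norm{T^l}_*\le C\varepsilon^l$ for all $l$. As $\varepsilon$ is
  arbitrary, $T$ is quasinilpotent on $Y$.

  Next, since $w_n\le 1$ and $T$ is a contraction on every $L_p$,
  \begin{displaymath}
    \norm{Tx}_Y\le\varepsilon\norm{x}_Y+\sum_{n<m}\norm{x}_{p_n}.
  \end{displaymath}
  For $n<m$ we have $2\le p_n<p_m$. H\"older's inequality gives
  $\theta_n\in(0,1]$ with
  \begin{displaymath}
    \norm{x}_{p_n}\le\norm{x}_2^{\theta_n}\norm{x}_{p_m}^{1-\theta_n}
    \le\norm{x}_2^{\theta_n}\bigl(\norm{x}_Y/c_m\bigr)^{1-\theta_n}.
  \end{displaymath}
  Hence $\norm{Tx}_Y<2\varepsilon$ whenever $\norm{x}_Y=1$ and
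  $\norm{x}_2$ is sufficiently small. By Lemma~\ref{inclusion}, every
  subspace of sufficiently large dimension contains such a vector.
\end{proof}

\begin{remark}
  A lattice carrying an operator as in Theorem~\ref{main-Lp}
  or~\ref{main-ss} cannot have atoms. Indeed, if $S$ is ideal
  irreducible and $e$ is an atom, then $S^le\ge ce$ for some $l\ge 1$
  and $c>0$, so that $S$ is not quasinilpotent. In particular, there is
  no such example on $\ell_2$ with its usual order, although there is
  one on $L_2$.
\end{remark}

\section{Applications to irreducible semigroups}
\label{sec:sg}

Let $\iS$ be the norm closure of $\{cT^l:c>0,\ l\ge 1\}$ in $L(Y)$. In
the terminology of~\cite{GT}, this is the
$\overline{\mathbb R^+}$-closed semigroup generated by $T$.

\begin{corollary}\label{semigroup}
  The semigroup $\iS$ is commutative and consists of positive,
  quasinilpotent, finitely strictly singular operators. It has no
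  non-trivial closed invariant subspaces; in particular, it is ideal
  irreducible and has no common eigenvectors. Every non-zero member of
  $\iS$ is injective, has dense range, and is not compact.
\end{corollary}

\begin{proof}
  Positivity and finite strict singularity pass to norm limits. So does
  quasinilpotence, because the spectral radius is continuous on a
  commutative Banach algebra. The assertion about invariant subspaces
  holds because $T\in\iS$. If $0\ne S\in\iS$, then the kernel of $S$ and
  the closure of its range are invariant under $T$. So they equal
  $\{0\}$ and $Y$, respectively. Finally, by
  \cite[Corollary~4.6]{GT}, an ideal irreducible
  $\overline{\mathbb R^+}$-closed semigroup of positive operators with a
  non-zero compact member contains a non-zero finite-rank projection.
  Such a projection on $Y$ is not injective.
\end{proof}

\begin{remark}
  Thus ``compact'' cannot be replaced with ``finitely strictly
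  singular'' in the theorems of de~Pagter and Drnov\v sek, nor in
  Corollary~4.6 or Theorem~7.5 of~\cite{GT}. This remains so if the
  lattice is reflexive and the semigroup is generated by one strongly
  expanding operator. When the results of~\cite{GT} are applied to a
  strictly singular operator, the assumption that its spectral radius is
  positive is therefore indispensable.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AA} Y.~A. Abramovich and C.~D. Aliprantis, \emph{An invitation
to operator theory}, Graduate Studies in Mathematics, vol.~50, Amer.
Math. Soc., Providence, RI, 2002.

\bibitem{AAB1} Y.~A. Abramovich, C.~D. Aliprantis, and O.~Burkinshaw,
\emph{Invariant subspaces of operators on $\ell_p$-spaces}, J. Funct.
Anal. \textbf{115} (1993), 418--424.

\bibitem{AAB2} Y.~A. Abramovich, C.~D. Aliprantis, and O.~Burkinshaw,
\emph{Invariant subspace theorems for positive operators}, J. Funct.
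Anal. \textbf{124} (1994), 95--111.

\bibitem{An} Anthropic, counterexample to the invariant subspace problem
on $\ell_2$, with a Lean~4 formalization, December~2, 2026; cited
after~\cite{QLp}.

\bibitem{CFPTT} I.~Chalendar, E.~Fricain, A.~I. Popov, D.~Timotin, and
V.~G. Troitsky, \emph{Finitely strictly singular operators between James
spaces}, J. Funct. Anal. \textbf{256} (2009), 1258--1268.

\bibitem{dP} B.~de~Pagter, \emph{Irreducible compact operators}, Math.
Z. \textbf{192} (1986), 149--153.

\bibitem{Dr} R.~Drnov\v sek, \emph{Common invariant subspaces for
collections of operators}, Integral Equations Operator Theory
\textbf{39} (2001), 253--266.

\bibitem{FTT} J.~Flores, P.~Tradacete, and V.~G. Troitsky,
\emph{Invariant subspaces of positive strictly singular operators on
Banach lattices}, J. Math. Anal. Appl. \textbf{343} (2008), 743--751.

\bibitem{GT} N.~Gao and V.~G. Troitsky, \emph{Irreducible semigroups of
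positive operators on Banach lattices}, Linear Multilinear Algebra
\textbf{62} (2014), 74--95. Numbering follows the 2012 arXiv version.

\bibitem{He} D.~A. Herrero, \emph{Normal limits of nilpotent operators},
Indiana Univ. Math. J. \textbf{23} (1974), 1097--1108.

\bibitem{LT} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach
spaces~II. Function spaces}, Springer, Berlin, 1979.

\bibitem{OAI} OpenAI, \emph{Backward intertwiners and a transitive
commutant}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{QLp} \emph{Quasinilpotent counterexamples to the invariant
subspace problem on reflexive $L^p$ spaces}, preprint, 2026,
arXiv:2612.12033.

\bibitem{R1} C.~J. Read, \emph{Quasinilpotent operators and the
invariant subspace problem}, J. London Math. Soc. (2) \textbf{56}
(1997), 595--606.

\bibitem{R2} C.~J. Read, \emph{Strictly singular operators and the
invariant subspace problem}, Studia Math. \textbf{132} (1999), 203--226.

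\bibitem{RS} V.~A. Rodin and E.~M. Semyonov, \emph{Rademacher series in
symmetric spaces}, Anal. Math. \textbf{1} (1975), 207--222.

\bibitem{Sch} H.~H. Schaefer, \emph{Topologische Nilpotenz irreduzibler
Operatoren}, Math. Z. \textbf{117} (1970), 135--140.

\bibitem{Si} G.~Sirotkin, \emph{A modification of Read's transitive
operator}, J. Operator Theory \textbf{55} (2006), 153--167.

\end{thebibliography}

\end{document}
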